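\documentclass{amsart}
\usepackage{amssymb}

\newcommand{\R}{{\mathbb R}}
\newcommand{\C}{{\mathbb C}}
\newcommand{\Z}{{\mathbb Z}}
\newcommand{\A}{{\mathbb A}}
\newcommand{\B}{{\mathbb B}}
\newcommand{\E}{{\mathbb E}}
\newcommand{\Id}{{\mathbb I}}
\newcommand{\Lin}{{\mathbb L}}
\newcommand{\rht}{\operatorname{H}^2}
\newcommand{\rto}{\R^{2,1}}
\newcommand{\SO}{\operatorname{SO}}
\newcommand{\SL}{\operatorname{SL}}
\newcommand{\GL}{\operatorname{GL}}
\newcommand{\so}{\SO(2,1)^0}
\newcommand{\sltr}{\SL(2,\R)}
\newcommand{\Hom}{\operatorname{Hom}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\xo}[1]{{\mathsf x}^0(#1)}
\newcommand{\xp}[1]{{\mathsf x}^+(#1)}
\newcommand{\xm}[1]{{\mathsf x}^-(#1)}

\newtheorem{thm}{Theorem}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem*{thm*}{Theorem}
\theoremstyle{remark}
\newtheorem*{remark*}{Remark}

\begin{document}

\title[Complete affine 5-manifolds]
{Complete affine 5-manifolds and cocompact Fuchsian groups}
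\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\section{Introduction}

Let $M$ be a closed orientable surface of genus at least two. A complete
affine $n$-manifold homotopy equivalent to $M$ amounts to a proper action of
$\pi_1(M)$ on $\R^n$ by affine transformations. Mess~\cite{Mess} showed that
a cocompact Fuchsian group is never the linear part of a proper action on
Minkowski $2+1$-space, and Goldman--Margulis~\cite{GM} gave a second proof.
By Fried--Goldman~\cite{FG}, this rules out $n=3$ altogether. We determine
all the dimensions that occur.

\begin{thm*}
The group $\pi_1(M)$ acts properly on $\R^n$ by affine transformations if and
only if $n\ge5$.
\end{thm*}

Earlier extensions of Mess's theorem restrict the linear part.
Labourie~\cite{Labourie} excludes the irreducible representations of
$\sltr$, and Danciger--Zhang~\cite{DZ} exclude Hitchin representations.
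In the other direction, Danciger--Gu\'eritaud--Kassel~\cite{DGK2} found
proper actions of $\pi_1(M)$ on $\R^6$, and
Bridgeman--Canary--Sambarino~\cite{BCS} have recently found many more. To our
knowledge both $n=4$ and $n=5$ were undecided. We settle them by two more
precise statements.

\begin{thm}\label{thm:five}
Every torsionfree cocompact discrete subgroup $G\subset\so$ acts properly and
freely on a $5$-dimensional affine space $\A$, with a linear part that
contains $\rto$ as an invariant subspace. The manifold $\A/G$ is
diffeomorphic to a vector bundle of rank three over $\rht/G$.
\end{thm}

\begin{thm}\label{thm:four}
Let $\Gamma$ be a finitely generated group of affine transformations acting
properly on $\R^4$. Then some subgroup of finite index in $\Gamma$ is
polycyclic, or free, or the product of a free group with $\Z$.
\end{thm}

The main theorem follows, because a proper action on $\R^n$ extends trivially
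to one on $\R^{n+1}$, and no subgroup of finite index in $\pi_1(M)$ is of a
type listed in Theorem~\ref{thm:four}. All three types occur, by Margulis's
examples~\cite{Margulis1,Margulis2} and their products with a line.

The action in Theorem~\ref{thm:five} is built from an automorphic form of
weight three. Holomorphic differentials were first used in this subject by
Labourie~\cite{Labourie}, to obstruct properness. We prove properness by the
method of contracting vector fields of
Danciger--Gu\'eritaud--Kassel~\cite{DGK1,DGK2}. The proof of
Theorem~\ref{thm:four} extends Margulis's opposite sign lemma to dimension
four and then applies \cite{GM}. Its algebraic part follows the pattern of
the work on Auslander's conjecture in low dimensions by
Fried--Goldman~\cite{FG}, Tomanov~\cite{Tomanov} and
Abels--Margulis--Soifer~\cite{AMS}.

\section{Background}

Let $\A$ be a real affine space with vector space of translations $V$, and
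write $\Lin(\gamma)\in\GL(V)$ for the linear part of an affine transformation
$\gamma$. A group $\Gamma$ acts \emph{properly} if, for each compact
$C\subset\A$, only finitely many $\gamma\in\Gamma$ satisfy
$\gamma C\cap C\neq\emptyset$. Such a group is discrete. If it is also
torsionfree, then it acts freely, so every $\Lin(\gamma)$ has $1$ as an
eigenvalue. If $Y\subset V$ is an invariant subspace, then $\Gamma$ acts on
the affine space $\A/Y$.

We write $\Gamma'$ for the commutator subgroup of $\Gamma$. When the Zariski
closure of $\Gamma$ is connected, its commutator subgroup is connected and is
the Zariski closure of $\Gamma'$.

Let $\E$ be Minkowski space, with vector space $\rto$ and inner product $\B$.
Let $g$ be an isometry of $\E$ whose linear part is a hyperbolic element of
$\so$, with eigenvalues $\lambda(g)<1<\lambda(g)^{-1}$. Let $\xm g$ and
$\xp g$ be future-pointing null eigenvectors for $\lambda(g)$ and
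$\lambda(g)^{-1}$. Let $\xo g$ be the fixed unit vector for which
$(\xm g,\xp g,\xo g)$ is positively oriented. Then $g$ preserves a line, its
\emph{axis}, along which it translates by $\alpha(g)\xo g$. The number
$\alpha(g)$ is the \emph{Margulis invariant}. It is invariant under
conjugation by isometries with linear part in $\so$, and
$\alpha(g^{-1})=\alpha(g)$. The following is proved in \S7 of \cite{GM}.

\begin{thm}[Goldman--Margulis]\label{thm:GM}
Let a torsionfree cocompact discrete subgroup $G\subset\so$ act on $\E$ by
isometries, with the inclusion as linear part. Then there exist
$g,h\in G-\{\Id\}$, possibly equal, with $\alpha(g)\alpha(h)\le0$.
\end{thm}

Besides Selberg's lemma and the Tits alternative, we use three further facts.
\begin{enumerate}
\item[(A)] If a finitely generated group of affine transformations acts
properly on $\R^3$ and is not virtually solvable, then its linear part
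preserves a Lorentzian inner product (Fried--Goldman~\cite{FG}).
\item[(B)] Let $R$ be a closed connected solvable normal subgroup of a Lie
group $H$, and let $\Gamma\subset H$ be discrete. Then $\Gamma\cap R$ is
polycyclic, and the closure of the image of $\Gamma$ in $H/R$ has solvable
identity component (Mostow and Auslander; see Chapters III--IV and
Theorem~8.24 of Raghunathan~\cite{Raghunathan}).
\item[(C)] In a Zariski dense subgroup of $\SL(n,\R)$, the elements whose
eigenvalues have distinct moduli are Zariski dense
(Benoist--Labourie~\cite{BL}, Prasad~\cite{Prasad}).
\end{enumerate}

\section{$\R^2$ and $\rto$}

Let $U=\R^2$, with standard basis $E_1,E_2$, and let $W$ be its symmetric
square. The product of $p,q\in U$ is written $pq\in W$. The discriminant
\[
\B(w,w)=b^2-4ac,\qquad w=aE_1^2+bE_1E_2+cE_2^2,
\]
is invariant under $\sltr$. It identifies $W$ with $\rto$ and gives the double
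covering $\sltr\to\so$.

Let $\rht$ be the upper half-plane, with coordinate $z=x+iy$. Its area form,
Laplacian and Hodge star are
\[
dA=y^{-2}\,dx\wedge dy,\qquad \Delta=y^2(\partial_x^2+\partial_y^2),\qquad
*dx=dy,\quad *dy=-dx.
\]
Put $v(z)=zE_1+E_2\in U\otimes\C$. Then
\begin{equation}\label{eq:v}
g\,v(z)=(cz+d)\,v(gz)\qquad\text{for }
g=\begin{bmatrix}a&b\\c&d\end{bmatrix}\in\sltr.
\end{equation}
Hence the map $N:\rht\to W$ given by
\[
N(z)=\frac{v(z)\overline{v(z)}}{2y}
=\frac{(x^2+y^2)E_1^2+2xE_1E_2+E_2^2}{2y}
\]
is $\sltr$-equivariant. It satisfies $\B(N,N)=-1$ and $\Delta N=2N$.

Every unit speed geodesic has the form $t\mapsto g(e^ti)$ with $g\in\sltr$.
Let $\tau=\tau(t)$ be its velocity, and attach to it the moving basis
\begin{equation}\label{eq:frame}
e_1=e^{t/2}gE_1,\qquad e_2=e^{-t/2}gE_2
\end{equation}
of $U$. Along the geodesic,
\begin{equation}\label{eq:N}
N=\frac{e_1^2+e_2^2}{2},\qquad dN(\tau)=\frac{e_1^2-e_2^2}{2},\qquad
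(*dN)(\tau)=e_1e_2 .
\end{equation}
By equivariance it suffices to check this at $z=i$ with $\tau=\partial_y$,
where it is immediate. The vector $e_1e_2$ does not depend on $t$. It is a
unit vector orthogonal to the null vectors $e_1^2$ and $e_2^2$, and
$\B(e_1^2,e_2^2)=-2$.

\section{The affine space of an automorphic form}

Let $G\subset\so$ be torsionfree, discrete and cocompact, and put $M=\rht/G$.
The group $G$ lifts to $\sltr$ (see Culler~\cite{Culler}), and we identify it
with a lift. Choose a nonzero holomorphic function $f$ on $\rht$ with
\[
f(gz)=(cz+d)^3f(z)\qquad(g\in G).
\]
Such functions are the holomorphic sections of a line bundle on $M$ whose
square is the cube of the canonical bundle. Its degree is three times
$\operatorname{genus}(M)-1$, so $f$ exists by Riemann--Roch.

Define $U$-valued $1$-forms $\omega$ and $\eta$ by
\[
\Omega=\omega+i\eta=f(z)\,v(z)\,dz .
\]
They are closed because $\Omega$ is holomorphic. By \eqref{eq:v} they are
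$G$-equivariant, that is, $g^*\Omega=g\,\Omega$. Multiply $U$-valued forms by
means of the product $U\times U\to W$. Since this product is commutative,
$\Omega\wedge\overline\Omega=-2i\,\omega\wedge\eta$. On the other hand
$\Omega\wedge\overline\Omega=-4iy|f|^2N\,dx\wedge dy$. Thus
\begin{equation}\label{eq:wedge}
\omega\wedge\eta=2y^3|f|^2\,N\,dA .
\end{equation}

The function $y^3|f|^2$ is $G$-invariant and $2-\Delta$ is invertible on
$C^\infty(M)$. So there is a unique $G$-invariant function $\psi$ with
\begin{equation}\label{eq:psi}
(2-\Delta)\psi=2y^3|f|^2 .
\end{equation}
At a minimum of $\psi$ we have $\Delta\psi\ge0$, so $\psi\ge0$. Since
$\psi\not\equiv0$, the strong maximum principle gives
\[
\epsilon:=\min\psi>0 .
\]
Consider the $G$-equivariant $W$-valued $1$-form
\[
\theta=\psi\,{*dN}-N\,{*d\psi}.
\]
Because $d\psi\wedge*dN=dN\wedge*d\psi$, equations \eqref{eq:wedge} and
\eqref{eq:psi} give
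\begin{equation}\label{eq:theta}
d\theta=(\psi\,\Delta N-N\,\Delta\psi)\,dA=(2\psi-\Delta\psi)\,N\,dA
=\omega\wedge\eta .
\end{equation}

Now let $\A$ be the set of pairs $s=(p,w)$ of smooth maps $p:\rht\to U$ and
$w:\rht\to W$ satisfying
\begin{equation}\label{eq:system}
dp=\omega,\qquad dw=\theta-p\,\eta .
\end{equation}
This is an inhomogeneous linear system in $(p,w)$, so $\A$ is an affine
subspace of the space of all pairs. The first equation is solvable because
$\omega$ is closed. For any solution $p$, the form $\theta-p\eta$ is closed by
\eqref{eq:theta}. Therefore evaluation at any point of $\rht$ is an affine
isomorphism $\A\to U\oplus W$, and $\dim\A=5$.

The group $G$ acts linearly on pairs of maps by
\[
(gs)(z)=g\big(s(g^{-1}z)\big).
\]
As $\omega$, $\eta$ and $\theta$ are equivariant, this action preserves $\A$
and restricts to an affine action on it. The translations of $\A$ are the
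solutions of $dp=0$, $dw=-p\eta$. Those with $p=0$ form an invariant subspace
isomorphic to $W=\rto$, and the quotient is $U$.

\section{Properness and displacement length}

To a point $s=(p,w)\in\A$ we associate the real $1$-form
\[
\sigma_s=\B(w,*dN)-\tfrac12\B(p^2,dN)
\]
on $\rht$. The construction is equivariant: $g^*\sigma_{gs}=\sigma_s$ for
$g\in G$.

\begin{lemma}\label{lem:monotone}
Along any unit speed geodesic, write $p=p_1e_1+p_2e_2$ in the basis
\eqref{eq:frame}. Then
\begin{equation}\label{eq:monotone}
\frac{d}{dt}\,\sigma_s(\tau)=\psi+\frac{p_1^2+p_2^2}{2}\ \ge\ \epsilon .
\end{equation}
\end{lemma}

\begin{proof}
By \eqref{eq:v}, along the geodesic $v$ is a complex multiple of
$ie_1+e_2$. Hence $\Omega(\tau)=(a+ib)(e_1-ie_2)$ for real functions $a,b$ of
$t$. That is,
\[
\omega(\tau)=ae_1+be_2,\qquad \eta(\tau)=be_1-ae_2 .
\]
Since $e_1'=e_1/2$ and $e_2'=-e_2/2$, the equation $dp=\omega$ becomes
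\begin{equation}\label{eq:p}
p_1'=a-\frac{p_1}{2},\qquad p_2'=b+\frac{p_2}{2}.
\end{equation}
By \eqref{eq:N},
\[
\sigma_s(\tau)=\B(w,e_1e_2)-\frac{p_1^2-p_2^2}{2}.
\]
Also by \eqref{eq:N}, the coefficient of $e_1e_2$ in $\theta(\tau)$ is $\psi$.
Its coefficient in $p\,\eta(\tau)$ is $bp_2-ap_1$. As $e_1e_2$ is constant,
the second equation of \eqref{eq:system} gives
\[
\frac{d}{dt}\,\B(w,e_1e_2)=\psi+ap_1-bp_2 .
\]
Finally \eqref{eq:p} gives
\[
\frac{d}{dt}\,\frac{p_1^2-p_2^2}{2}=ap_1-bp_2-\frac{p_1^2+p_2^2}{2}.
\]
Subtracting yields \eqref{eq:monotone}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:five}]
Fix $z_0\in\rht$, and let $\nu(s)$ be the norm of $\sigma_s$ at $z_0$. This is
a continuous function on $\A$. By equivariance, the norm of $\sigma_s$ at
$gz_0$ is $\nu(g^{-1}s)$. Integrating \eqref{eq:monotone} along the geodesic
from $z_0$ to $gz_0$ gives
\[
\epsilon\,\operatorname{dist}(z_0,gz_0)\le \nu(s)+\nu(g^{-1}s).
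\]
If $s$ and $g^{-1}s$ lie in a given compact set, this bounds
$\operatorname{dist}(z_0,gz_0)$, which leaves only finitely many $g\in G$. So
the action is proper. It is free because $G$ is torsionfree.

By \eqref{eq:monotone}, $\sigma_s$ is positive on the outward normal to every
large circle about $z_0$, so it has a zero $\pi(s)$. Again by
\eqref{eq:monotone}, this zero is unique and nondegenerate. Thus
$\pi:\A\to\rht$ is smooth and equivariant. Since $*dN$ maps $T_z\rht$ onto
$N(z)^\perp$, the equation $\sigma_s(z)=0$ expresses the component of $w(z)$
in $N(z)^\perp$ as a smooth function of $z$ and $p(z)$, and imposes no other
condition. Therefore
\[
s\longmapsto\big(z,\ p(z),\ \B(w(z),N(z))\big),\qquad z=\pi(s),
\]
is an equivariant diffeomorphism $\A\to\rht\times U\times\R$, where $G$ acts
trivially on the last factor. The quotient is a vector bundle of rank three
over $M$.
\end{proof}

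\section{Opposite signs in dimension four}

We turn to obstructions. In this section $\Gamma$ is a group of affine
transformations of an arbitrary affine space $\A$, and all vector spaces carry
auxiliary Euclidean norms. Let $Y\subset V$ be an invariant subspace. If
$k\in\Gamma$ and $\Lin(k)$ fixes $Y$ pointwise, then the displacement
$kq-q\in V$ of a point $q\in\A$ depends only on the image $z$ of $q$ in
$\A/Y$. We denote it by $\delta_k(z)$.

\begin{lemma}\label{lem:return}
Let $Y$ and $k$ be as above. Suppose that $\gamma_j\in\Gamma$ and
$z_j\in\A/Y$ are such that the sequences $\gamma_j^{-1}z_j$ and
$\Lin(\gamma_j)^{-1}\delta_k(z_j)$ are bounded. If the conjugates
$\gamma_j^{-1}k\gamma_j$ take infinitely many values, then $\Gamma$ does not
act properly.
\end{lemma}

\begin{proof}
Lift $\gamma_j^{-1}z_j$ to a bounded sequence $q_j\in\A$. Then
$\gamma_j^{-1}k\gamma_j\,q_j=q_j+\Lin(\gamma_j)^{-1}\delta_k(z_j)$ is also
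bounded.
\end{proof}

The first application is a form of the stable manifold argument
of~\cite{FG}.

\begin{lemma}\label{lem:saddle}
Suppose that $\Lin(\Gamma)$ fixes $Y$ pointwise and acts irreducibly on $V/Y$,
where $\dim V/Y\ge2$. Suppose that some $g\in\Gamma$ has on $V/Y$ one simple
eigenvalue of modulus less than $1$, and that its other eigenvalues on $V/Y$
have modulus greater than $1$. Then $\Gamma$ does not act properly.
\end{lemma}

\begin{proof}
The element $g$ fixes a point $o\in\A/Y$. Let $P\subset V/Y$ be its expanding
hyperplane, and choose $k\in\Gamma$ not preserving $P$. The affine hyperplanes
$o+P$ and $k^{-1}(o+P)$ are not parallel, so they share a point $z$. Then
$g^{-j}z\to o$. Moreover $kz-z\in P$, so $\delta_k(z)$ lies in the preimage of
$P$ in $V$. This preimage is the direct sum of $Y$ and the expanding subspace
of $\Lin(g)$. Hence $\Lin(g)^{-j}\delta_k(z)$ is bounded.

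The elements $g^{-j}kg^j$ are distinct, since otherwise $k$ would commute with
a positive power of $g$ and preserve $P$. Apply Lemma~\ref{lem:return} with
$\gamma_j=g^j$.
\end{proof}

Suppose now that $\dim\A=4$. We call an invariant line $Z\subset V$
\emph{Lorentzian} if the following hold:
\begin{itemize}
\item $\Gamma$ acts on $Z$ by a positive character $\chi$;
\item $\A/Z$ identifies with $\E$ so that $\Gamma$ acts on it by isometries,
with linear part a homomorphism $\rho:\Gamma\to\so$ whose image is Zariski
dense in $\SO(2,1)$.
\end{itemize}
The symbols $\alpha(g)$, $\lambda(g)$, $\xp g$, and so on then refer to the
action on $\A/Z$. Although $\Gamma$ is not assumed to act properly on $\A/Z$,
Margulis's sign condition~\cite{Margulis1,Margulis2} is still necessary for
properness on $\A$.

\begin{lemma}\label{lem:sign}
Let $Z$ be a Lorentzian line. Suppose that $g,h\in\Gamma$ have hyperbolic
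images under $\rho$, and that $\alpha(g)\alpha(h)\le0$. Then $\Gamma$ does not
act properly on $\A$.
\end{lemma}

\begin{proof}
If one of the two invariants vanishes, replace the other element by that one,
so that both vanish. Inverting $g$ or $h$ if necessary, assume that
$\chi(g)\ge1$ and $\chi(h)\ge1$. Conjugating $h$, assume that $\xp g$ and
$\xm h$ are not proportional. Choose positive integers $m_j,n_j\to\infty$ with
$m_j\alpha(h)+n_j\alpha(g)$ bounded, and put
\[
\gamma_j=h^{m_j}g^{n_j}.
\]

\emph{Bounded points in $\E$.} This step is Margulis's argument. The plane
through the axis of $g$ parallel to $\xp g^\perp$ meets the plane through the
axis of $h$ parallel to $\xm h^\perp$ in a line $o+\R u$. Take $u$ to be the
unit vector for which $(\xm h,\xp g,u)$ is positively oriented. Then
\begin{equation}\label{eq:u}
u\in\xo g+\R\,\xp g,\qquad u\in\xo h+\R\,\xm h .
\end{equation}
Indeed, these relations clearly hold up to sign. To check the first sign, note
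that $\det(y,\xp g,\xo g)$ is a constant multiple of $\B(y,\xp g)$, so it has
the same sign for $y=\xm h$ as for $y=\xm g$. The second sign is checked in
the same way.

Let $o_j=o+n_j\alpha(g)u$. By \eqref{eq:u},
\begin{align*}
g^{-n_j}o_j&=o+O\big(1+n_j\lambda(g)^{n_j}\big),\\
h^{m_j}o_j&=o+\big(m_j\alpha(h)+n_j\alpha(g)\big)\xo h
+O\big(1+m_j\lambda(h)^{m_j}\big),
\end{align*}
where we have used $n_j\alpha(g)=O(m_j)$. So the points $b_j=h^{m_j}o_j$ and
$\gamma_j^{-1}b_j$ are bounded in $\E$.

\emph{Growth of vectors.} Let $\xi_j$ be the Euclidean unit vector in the
direction of $\rho(h)^{m_j}\xp g$, and let $\Xi_j\subset V$ be the preimage of
$\R\xi_j$. We claim that
\begin{equation}\label{eq:bounded}
\Lin(\gamma_j)^{-1}\text{ is bounded on }\Xi_j,\text{ uniformly in }j.
\end{equation}
Start with a unit vector $y_0\in\Xi_j$, and apply $\Lin(h)^{-1}$ $m_j$ times
and then $\Lin(g)^{-1}$ $n_j$ times. Call the successive vectors $y_i$, and
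their images in $\rto$ $\bar y_i$. Since $\B(\xp g,\xm h)\ne0$, the norm of
$\rho(h)^r\xp g$ is comparable to $\lambda(h)^{-r}$ for $r\ge0$. Hence
$|\bar y_i|\le C\lambda(h)^i$ for $i\le m_j$. Each later step multiplies
$\bar y_i$ by $\lambda(g)$. So $\sum_i|\bar y_i|$ is bounded independently of
$j$ and $y_0$. Fix a complement to $Z$, and let $\zeta_i$ be the $Z$-component
of $y_i$. As $\chi(g),\chi(h)\ge1$, we have
$|\zeta_{i+1}|\le|\zeta_i|+C'|\bar y_i|$. This proves \eqref{eq:bounded}.

The vectors $\xi_j$ and $u_j=\rho(h)^{m_j}u$ form a basis of $\xi_j^\perp$.
They converge to a positive multiple of $\xp h$ and to $\xo h$, respectively.
The sequence $\rho(\gamma_j)^{-1}u_j=\rho(g)^{-n_j}u$ is bounded by
\eqref{eq:u}. With \eqref{eq:bounded}, this shows that
\begin{equation}\label{eq:boundedperp}
\rho(\gamma_j)^{-1}\text{ is bounded on }\xi_j^\perp,\text{ uniformly in }j.
\end{equation}

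\emph{The element $k$.} The group $\rho(\Gamma')$ is Zariski dense. By (C),
applied to its preimage in $\sltr$, there exists $k\in\Gamma'$ such that
$\rho(k)$ is hyperbolic and does not preserve $\R\,\xp h$. Then $\chi(k)=1$
and $\B(\xp h,\xo k)\neq0$.

If $\xi$ is a null vector with $\B(\xi,\xo k)\ne0$, then
\[
\xi^\perp\longrightarrow\rto/\R\xi,\qquad y\longmapsto\rho(k)y-y
\]
is an isomorphism. For the image of $\rho(k)-\Id$ is $\xo k^\perp$, which does
not contain $\xi$, and its kernel is $\R\,\xo k$, which is not contained in
$\xi^\perp$. For $\xi=\xi_j$ and $j$ large, these isomorphisms have uniformly
bounded inverses. Consequently there are bounded points
\[
z_j\in b_j+\xi_j^\perp\qquad\text{with}\qquad kz_j-z_j\in\R\xi_j .
\]
By \eqref{eq:boundedperp} the points $\gamma_j^{-1}z_j$ are bounded. The
vectors $\delta_k(z_j)$ are bounded and lie in $\Xi_j$, so
$\Lin(\gamma_j)^{-1}\delta_k(z_j)$ is bounded by \eqref{eq:bounded}.

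Finally, consider the two fixed points of $\rho(k)$ on the circle at infinity.
Their images under $\rho(h)^{-m_j}$ converge to the direction of $\xm h$,
which differs from that of $\xp g$. So the two distinct fixed points of
$\rho(\gamma_j^{-1}k\gamma_j)$ both converge to the direction of $\xm g$.
These conjugates therefore take infinitely many values, and
Lemma~\ref{lem:return} applies with $Y=Z$.
\end{proof}

\section{Reduction to Lorentzian geometry}

Let $\Gamma$ be a finitely generated group of affine transformations acting
properly on a $4$-dimensional affine space $\A$. To prove
Theorem~\ref{thm:four} we may pass to subgroups of finite index. So assume
that $\Gamma$ is torsionfree and has connected Zariski closure. If $\Gamma$ is
solvable, then it is virtually polycyclic by (B). Assume from now on that it
is not solvable. Since its Zariski closure is connected, neither $\Gamma$ nor
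any term of its derived series is virtually solvable.

\begin{lemma}\label{lem:structure}
After passing to a subgroup of finite index, $\Gamma$ has a Lorentzian line
$Z$ for which $G=\rho(\Gamma)$ is discrete and $K=\ker\rho$ is polycyclic.
\end{lemma}

We first deduce Theorem~\ref{thm:four} from this lemma. By Selberg's lemma we
may assume that $G$ is torsionfree.

The group $K$ acts on $\A/Z$ by translations, and these form a $G$-invariant
subgroup of $\rto$. Suppose that this subgroup is nonzero. Then it spans
$\rto$, so $K$ has Hirsch length at least $3$. For $\gamma\notin K$, the
polycyclic group $\langle K,\gamma\rangle$ has Hirsch length $r\ge4$. It has a
subgroup $\Lambda$ of finite index which is the fundamental group of a closed
aspherical $r$-manifold. The aspherical $4$-manifold $\A/\Lambda$ thus has
nonzero homology mod $2$ in degree $r\geq4$, so it is compact. By properness
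$\Lambda$ has finite index in $\Gamma$, which is a contradiction.

Hence $K$ acts trivially on $\A/Z$. If $k\in K$ is not the identity, then
$q\mapsto kq-q$ is an affine function $\A\to Z$ without zeros, so it is
constant. Thus $K$ is a discrete group of translations along $Z$, and is
trivial or infinite cyclic. In the second case the positive character $\chi$
preserves $K$, so $\chi=1$ and $K$ is central.

The action on $\A/Z$ now factors through $G$. If $G$ were cocompact,
Theorem~\ref{thm:GM} and Lemma~\ref{lem:sign} would contradict properness.
So $\rht/G$ is a noncompact surface and $G$ is free. The central extension
splits, and $\Gamma\cong G\times K$. This proves Theorem~\ref{thm:four}. \qed

\begin{proof}[Proof of Lemma~\ref{lem:structure}]
Let $H$ be the Zariski closure of $\Lin(\Gamma)$ in $\GL(V\otimes\C)$. The
polynomial $\det(\,\cdot-\Id)$ vanishes on $H$, and $H$ is an irreducible
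variety. Therefore:
\begin{enumerate}
\item[($*$)] in any invariant filtration of $V\otimes\C$, there is a
successive quotient on which every element of $H$ has the eigenvalue $1$.
\end{enumerate}

\emph{Step 1: $V$ has an invariant line or an invariant hyperplane.}
Otherwise $V$ is irreducible or has two composition factors of dimension $2$.
Each composition factor of $V\otimes\C$ is then a nonreal character, or has
dimension $2$ or $4$. A connected irreducible algebraic subgroup of
$\GL(2,\C)$ contains $\SL(2,\C)$. In $\GL(4,\C)$, the commutator subgroup of
such a group is $\SL(4,\C)$, $\operatorname{Sp}(4,\C)$, $\SO(4,\C)$, or
$\SL(2,\C)$ acting on binary cubics. All of these contain $-\Id$. This
contradicts ($*$).

\emph{Step 2: if $V$ has an invariant hyperplane $V_0$, then $V_0$ is
irreducible and has an invariant complement.}
The affine group of the line $\A/V_0$ is metabelian. So $\Lambda=\Gamma''$
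preserves each affine hyperplane parallel to $V_0$, and acts properly on it.
By the Tits alternative $\Lambda$ contains a free group $F$ of rank two. By
(A), every finitely generated subgroup of $\Lambda$ containing $F$ preserves a
Lorentzian inner product on $V_0$. The linear part of $F$ is not virtually
solvable, so its Zariski closure contains the corresponding group $\SO(2,1)$.
Hence this inner product is unique up to scale, and $\Lambda$ acts on $V_0$ as
a Zariski dense subgroup of $\SO(2,1)$. In particular $V_0$ is irreducible.

Let $\gamma\in\Lambda$. All displacements $\gamma q-q$ lie in $V_0$, and so
does the image of $\Lin(\gamma)-\Id$. If this image were all of $V_0$, then
$\gamma$ would have a fixed point. Therefore
$\operatorname{rank}(d-\Id)\le2$ for all $d\in\Lin(\Lambda)$, and hence for
all $d$ in its real Zariski closure
\[
D\subset\SO(2,1)\ltimes\Hom(V/V_0,V_0).
\]
The intersection of $D$ with $\Hom(V/V_0,V_0)$ is a linear subspace invariant
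under $\so$. It is not the whole space, since otherwise $D$ would contain
elements with $\operatorname{rank}(d-\Id)=3$. So it is zero, and $D$ is
semisimple. Thus the vectors fixed by $\Lin(\Lambda)$ form a line
complementary to $V_0$. This line is $\Gamma$-invariant because $\Lambda$ is
normal.

\emph{Step 3: $V$ has an invariant line $Z$ with $V/Z$ irreducible.}
By Steps 1 and 2 we may assume that $V$ has an invariant line $Z$ and no
invariant hyperplane. If $V/Z$ is reducible, then $Z$ lies in an invariant
plane $Y$. The action on $Y$ is triangular, so $\Gamma''$ fixes $Y$ pointwise.
As $\Gamma$ is not solvable, $\Gamma''$ has Zariski dense image in $\SL(V/Y)$.
By (C) this image contains a hyperbolic element. Lemma~\ref{lem:saddle},
applied to $\Gamma''$, contradicts properness.

\emph{Step 4: $\Gamma$ preserves a Lorentzian inner product on $V/Z$ up to
scale.}
The Zariski closure of the image of $\Gamma$ in $\GL(V/Z)$ is connected,
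irreducible and not solvable. Its center consists of scalars, and its
commutator subgroup is either $\SL(3,\R)$ or $\SO(Q)$ for a nondegenerate
quadratic form $Q$.

Suppose that it is $\SL(3,\R)$, a case also excluded in~\cite{Tomanov}. By
(C), some $g\in\Gamma'$ has on $V/Z$ three real eigenvalues, none equal to
$\pm1$. Their product is $1$, so $g$ or $g^{-1}$ has exactly one eigenvalue of
modulus less than $1$. Lemma~\ref{lem:saddle}, applied to $\Gamma'$ with
$Y=Z$, again contradicts properness.

So, after passing to finite index, $\gamma\in\Gamma$ acts on $Z$ by
$\chi(\gamma)>0$ and on $V/Z$ by $\mu(\gamma)\rho(\gamma)$, where
$\mu(\gamma)>0$ and $\rho(\gamma)\in\SO(Q)^0$. In the Lie group of all affine
transformations of this form, the kernel of $\rho$ is connected and solvable.
By (B), $K$ is polycyclic and the Lie algebra of the closure of
$G=\rho(\Gamma)$ is solvable. This Lie algebra is normalized by the Zariski
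dense group $G$. It is therefore an ideal in the simple Lie algebra of
$\SO(Q)$, and must be zero. Thus $G$ is discrete. Since $G$ is infinite, $Q$
is indefinite, and we may identify $V/Z$ with $\rto$.

\emph{Step 5: $\mu=1$.}
Suppose that $\mu(g_0)>1$ for some $g_0\in\Gamma$. The image of $H$ in
$\GL((V/Z)\otimes\C)$ contains $\SO(2,1)$, hence also the scalar $\mu(g_0)$.
By ($*$), it follows that $\chi=1$.

The function $\tr\circ\rho$ is unbounded on the coset $g_0\Gamma'$. For
otherwise each linear form $X\mapsto\tr(\rho(g_0\gamma)X)$, with
$\gamma\in\Gamma'$, would be bounded on $\rho(\Gamma')$. By Burnside's theorem
these forms span the dual of $\operatorname{End}(\rto)$. So $\rho(\Gamma')$
would be bounded, whereas it is Zariski dense in $\SO(2,1)$.

We can therefore choose $g\in g_0\Gamma'$ such that $\rho(g)$ is hyperbolic
and its least eigenvalue $\lambda$ satisfies $\mu(g_0)\lambda<1$. The
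eigenvalues of $g$ on $V/Z$ are
\[
\mu(g_0)\lambda<1<\mu(g_0)<\mu(g_0)\lambda^{-1}.
\]
Lemma~\ref{lem:saddle} with $Y=Z$ contradicts properness. Hence $\mu=1$, and
$Z$ is Lorentzian.
\end{proof}

\begin{remark*}
The action in Theorem~\ref{thm:five} permutes a two-parameter family of
parallel Minkowski spaces, one for each solution $p$ of $dp=\omega$. An element
$g\neq\Id$ of $G$ preserves exactly one of them. By Lemma~\ref{lem:monotone},
its Margulis invariant there equals, up to a sign independent of $g$, the
integral of
\[
2(2-\Delta)^{-1}\big(y^3|f|^2\big)+\tfrac12(p_1^2+p_2^2)
\]
over the corresponding closed geodesic. In \cite{GM} the Margulis invariant is
a first derivative of length, and for this reason cannot keep one sign. The
expression above has instead the shape of Wolf's formula~\cite{Wolf} for the
Weil--Petersson Hessian of length, with a form of weight three in place of a
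quadratic differential. This analogy with a second derivative suggested the
construction.
\end{remark*}

\begin{remark*}
Theorem~\ref{thm:four} also excludes nonorientable closed hyperbolic surfaces
in dimensions $n\le4$. The construction in dimension five extends to those of
even Euler characteristic. Their holonomy lifts to the group of real
$2\times2$ matrices of determinant $\pm1$, the obstruction being the Euler
class mod $2$. Such a lift acts on the space of forms $\omega$ attached to its
orientation preserving subgroup, through an involution that anticommutes with
$*$. So some $\omega\ne0$ is equivariant for the whole group. The forms
$\eta=*\omega$ and $\theta$ are then equivariant up to the determinant. If the
action on $w$ is twisted by the determinant, then $\A$ is preserved,
$s\mapsto\sigma_s$ is equivariant, and the proof of properness is unchanged.
For odd Euler characteristic no such lift exists, and we do not decide whether
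dimension five occurs.
\end{remark*}

\end{document}
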